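\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\reg}{\operatorname{reg}}
\begin{document}
\title[Gradient Estimates]{Gradient estimates for minimal surface systems up to the critical dilation in general codimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an a priori interior gradient estimate for the minimal surface system when the two largest singular values of the gradient satisfy $\lambda_1\lambda_2^p\le\Lambda$ with $p<2$, or with $p=2$ and $\Lambda$ small. The estimate is false for every $p>2$. The same approach shows that an entire minimal graph with $\lambda_1\lambda_2$ bounded either has bounded slope or is a hypersurface of an affine subspace.
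\end{abstract}
\maketitle

\section{Introduction}

In this paper, we find the critical exponent for a priori \emph{interior} gradient estimates for the minimal surface system
\begin{equation}
\sum_{i,j=1}^n\partial_i\left(\sqrt{\det g}\,g^{ij}\partial_ju\right)=0,\qquad g=I+(Du)^TDu,\label{MSS}
\end{equation}
where $u$ maps a domain of $\R^n$ into $\R^m$ and $n,m\ge2$. The exponent refers to conditions $\lambda_1\lambda_2^p\le\Lambda$ on the singular values $\lambda_1\ge\cdots\ge\lambda_n\ge0$ of $Du$. For $p=\Lambda=1$, the estimate is due to M.-T. Wang [Wm2].

A smooth map solves (\ref{MSS}) exactly when its graph is minimal in $\R^n\times\R^m$. In codimension one, $\lambda_2=0$ and no condition is needed, by the theorem of Bombieri-De Giorgi-Miranda [BDM]. In higher codimension, $\lambda_2$ measures how far $Du$ is from having rank one. The product $\lambda_1\lambda_2$, called the \emph{2-dilation}, is the largest factor by which $u$ stretches area.

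Our main result is the following.

\begin{theorem}
There is $\delta=\delta(n)>0$ with the following property. Let $u$ be a smooth solution to (\ref{MSS}) on $B_R(0)\subset\R^n$, and suppose that for some constant $L$,
\begin{equation}
\lambda_1\lambda_2^2\le\delta\quad\text{wherever }\lambda_1\ge L.\label{H}
\end{equation}
Then, with $T=\sup_{B_R(0)}|u-u(0)|/R$, we have
\[
|Du(0)|\le C(n,L)\exp\left[C(n,L)\,T\ln^2(2+T)\right].
\]
\end{theorem}

Condition (\ref{H}) holds if $\lambda_1\lambda_2^p\le\Lambda$ with $0<p<2$ and \emph{any} $\Lambda$. In particular, the 2-dilation may be unbounded. By Finn's examples in codimension one [F], the growth in $T$ is optimal up to the logarithmic factor. The exponent $2$ in (\ref{H}) cannot be raised.

\begin{theorem}
Let $p>2$, $\Lambda>0$, and $n,m\ge3$. There is a uniformly bounded sequence of analytic solutions $u_j:B_1\subset\R^n\to\R^m$ to (\ref{MSS}), all satisfying $\lambda_1\lambda_2^p\le\Lambda$, such that $|Du_j(0)|\to\infty$.
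\end{theorem}

An immediate consequence of Theorem 1.1 is that entire solutions of linear growth satisfying (\ref{H}) have bounded gradient. For $p=1$ we can drop the growth assumption, and we find that nothing beyond codimension one occurs at unbounded slope.

\begin{theorem}
Let $u$ be a smooth solution to (\ref{MSS}) on $\R^n$ with $\lambda_1\lambda_2$ bounded. Then either $Du$ is bounded, or $n\ge8$ and
\[
u(x)=u(0)+f(x)\,\xi,
\]
where $\xi\in\R^m$ is a constant unit vector and $f$ solves the minimal surface equation.
\end{theorem}

Both alternatives have nonlinear examples. The first contains the smooth resolutions by Ding-Yuan [DY] of the Lawson-Osserman cones [LO], and the second contains the graphs of Bombieri-De Giorgi-Giusti [BDG]. Entire solutions with bounded gradient are affine if $n=3$ [B], [FC], or if $\sup\lambda_1\lambda_2<\sqrt2$ [DJX]. Hence every entire area-decreasing minimal graph, in any dimension and codimension, is a hypersurface of an affine subspace.

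In dimension two, Gregori [G] obtained gradient bounds for (\ref{MSS}) without any condition on the singular values. For $n=m=3$ this is impossible, because of the singular special Lagrangian graphs of Nadirashvili-Vl\u{a}du\c{t} [NV] and D. Wang-Yuan [WY2]. In those examples $\lambda_2$ stays away from zero as $\lambda_1\to\infty$. Wang's estimate [Wm2] was revisited through the maximum principle by Dimler [D] and Wan [Wa], still for 2-dilation at most one.

The closest earlier work on entire solutions is by Ding-Jost-Xin [DJX]. For bounded 2-dilation they proved Euclidean volume growth, multiplicity one of the tangent cones at infinity, and a Liouville theorem under growth assumptions. For 2-dilation below $\sqrt2$, where $\ln\sqrt{\det g}$ is still subharmonic, they showed that entire solutions are affine if $n\le7$, and that otherwise the tangent cones at infinity of nonaffine solutions are quasi-cylindrical. Theorem 1.3 has no smallness assumption, and it describes the graph itself rather than its tangent cones.

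Our strategy is that of D. Wang-Yuan [WY1] for the special Lagrangian equation, which has its roots in [BDM] and Trudinger [T]. One looks for a Lipschitz function $b$ of size $\ln\lambda_1$ satisfying a Jacobi inequality in the integral sense. The mean value inequality bounds $b$ by an integral, and the Jacobi inequality and the divergence structure bound that integral by the height of the graph. In [WY1] the choice is $b=\ln\sqrt{1+\lambda_{\max}^2}$.

There are two obstacles for a general minimal graph. First, the Laplacian of this function contains cross terms of size $\lambda_1\lambda_2$ with no sign. We replace it, where the slope is large, by $-\ln\psi$ with
\[
\psi=\frac1{\sqrt{\det g}}+\operatorname{tr}g^{-1}-(n-1).
\]
The added trace is of lower order in size. However, it makes one block of the second fundamental form appear in the Laplacian with the large weight $\lambda_1$. An unbalanced splitting of the cross terms, in the spirit of the ``twist-multiplication'' of [WY1], then leaves an error of size $\lambda_1\lambda_2^2$. Second, for $p>1$ the available volume bound is no longer linear in the height. We compensate by estimating all the moments of $b$. In Theorem 1.3, the large weight forces the graph to become a hypersurface at infinity, and the fast decay of positive Jacobi fields then forces it to be one exactly.

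We do not know whether Theorem 1.1 holds with a large constant in place of $\delta$, whether Theorem 1.2 holds for $m=2$, or whether Theorem 1.3 holds under (\ref{H}) alone.

\textbf{Notation.} We write $M$ for the graph of $u$, and $(x,y)$ for points of $\R^n\times\R^m$. The balls of radius $r$ about the origin in $\R^n$ and $\R^{n+m}$ are $B_r$ and $\BB_r$. The operators $\nabla$ and $\Delta$ refer to the metric $g$, while $D$ is Euclidean and $|Du|=\lambda_1$. We set $v=\sqrt{\det g}$ and $dv_g=v\,dx$. Constants $C$ depend only on $n$ in Section 2, and only on $n$ and $L$ in Section 3. In Sections 4 and 5 they may depend on all the fixed data, but not on $\varepsilon$ or $j$.

\section{Preliminary inequalities}

System (\ref{MSS}) says that $\Delta u=0$. Adding zero components, we assume $m\ge n$. At a given point, choose orthonormal bases $a_i$ of $\R^n$ and $\xi_\alpha$ of $\R^m$ with $Du\,a_i=\lambda_i\xi_i$. Put $\lambda_\alpha=0$ and $a_\alpha=0$ for $\alpha>n$, and let
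\[
c_\alpha=\frac1{\sqrt{1+\lambda_\alpha^2}},\quad s_\alpha=\lambda_\alpha c_\alpha,\quad e_i=c_ia_i+s_i\xi_i,\quad \nu_\alpha=c_\alpha\xi_\alpha-s_\alpha a_\alpha .
\]
Then $e_i$ and $\nu_\alpha$ are orthonormal tangent and normal frames. Let $h_{\alpha ik}=\langle h(e_i,e_k),\nu_\alpha\rangle$ be the components of the second fundamental form. We set
\[
|h'|^2=\sum_{\alpha\ge2}\sum_{i,k}h_{\alpha ik}^2,\qquad w=\frac1v,\qquad E=|\nabla u|^2=\sum_is_i^2,
\]
so that $\psi=w+1-E$.

\begin{lemma}
For a smooth solution to (\ref{MSS}), we have
\begin{gather}
\nabla_kw=-w\sum_i\lambda_ih_{iik},\qquad\nabla_kE=2\sum_is_ic_ih_{iik},\label{grad}\\
\Delta w=-w\Big[|h|^2+\sum_k\sum_{i\ne j}\lambda_i\lambda_j\left(h_{ijk}h_{jik}-h_{iik}h_{jjk}\right)\Big],\label{lapw}\\
\Delta E=2\sum_{\alpha,i,k}\left(c_\alpha^2-s_i^2\right)h_{\alpha ik}^2.\label{lapE}
\end{gather}
\end{lemma}

\begin{proof}
The formulas for $w$ are standard; see [FC], [Wm1], or [DJX, Section 2]. For $E$, note that
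\[
\nabla_iu=s_i\xi_i,\qquad\nabla^2_{ik}u=\sum_\alpha c_\alpha h_{\alpha ik}\xi_\alpha,\qquad\operatorname{Ric}(e_i,e_i)=-\sum_{\alpha,k}h_{\alpha ik}^2.
\]
These give the second identity in (\ref{grad}). With the Bochner formula for the harmonic functions $u^\alpha$, they give (\ref{lapE}).
\end{proof}

\begin{lemma}
There is $\delta=\delta(n)\in(0,1)$ such that, at any point where $\lambda_1\ge1/\delta$ and $\lambda_1\lambda_2^2\le\delta$, we have
\begin{equation}
v\le2\lambda_1,\qquad\frac1{2\lambda_1}\le\psi\le\frac2{\lambda_1},\label{size}
\end{equation}
and
\begin{equation}
\Delta\ln\frac1\psi\ge\frac12|\nabla\ln\psi|^2+\frac12|h|^2+\frac{|h'|^2}{n\psi}.\label{pJ}
\end{equation}
\end{lemma}

\begin{proof}
Step 1. Since $\lambda_2^2\le\delta/\lambda_1\le\delta^2$, we have
\[
1-C\delta\le w\lambda_1\le1,\qquad|1-E|=\Big|c_1^2-\sum_{i\ge2}s_i^2\Big|\le\frac{C\delta}{\lambda_1}.
\]
For small $\delta$ this gives (\ref{size}), and also
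\begin{equation}
|\psi-w|\le C\delta\psi,\qquad\lambda_2^2\le2\delta\psi,\qquad\psi\le2\delta.\label{small}
\end{equation}

Step 2. Every product in the sum in (\ref{lapw}) has a factor whose first index is at least $2$. Its coefficient satisfies $w\lambda_i\lambda_j\le\lambda_2$. Therefore
\begin{equation}
\Delta w\le-w|h|^2+C\lambda_2|h||h'|\le-w|h|^2+\frac1n|h'|^2+C\lambda_2^2|h|^2.\label{twist}
\end{equation}

The coefficient $c_\alpha^2-s_i^2=c_i^2-s_\alpha^2$ in (\ref{lapE}) is at least $-1$ if $\alpha=i=1$. It is at least $-\lambda_2^2$ if exactly one of $\alpha,i$ equals $1$, and at least $1-2\lambda_2^2$ if $\alpha,i\ge2$. Each matrix $(h_{\alpha ik})_{i,k}$ is symmetric and trace free, so $h_{\alpha11}^2\le(n-1)\sum_{i\ge2}h_{\alpha ii}^2$ and
\[
|h'|^2\le n\sum_{\alpha\ge2}\sum_{i\ge2}\sum_kh_{\alpha ik}^2.
\]
It follows that
\begin{equation}
\Delta E\ge\frac2n|h'|^2-2\sum_kh_{11k}^2-4\lambda_2^2|h|^2.\label{Elow}
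\end{equation}

Step 3. By (\ref{grad}), $\nabla_k\psi=-\sum_i(w\lambda_i+2s_ic_i)h_{iik}$. The coefficient with $i=1$ is at least $1/2$, and the others are at most $3\lambda_2$. Thus
\[
\sum_kh_{11k}^2\le8|\nabla\psi|^2+C\lambda_2^2|h|^2.
\]
Combining this with (\ref{small}), (\ref{twist}) and (\ref{Elow}), we get
\[
\Delta\psi\le-(1-C\delta)\psi|h|^2-\frac1n|h'|^2+16|\nabla\psi|^2.
\]
Since $\Delta\ln(1/\psi)=-\Delta\psi/\psi+|\nabla\ln\psi|^2$, inequality (\ref{pJ}) follows once $C\delta\le1/2$ and $32\delta\le1/2$.
\end{proof}

From now on $\delta$ is the constant of Lemma 2.2, and we enlarge $L$ so that $L\ge1/\delta$. Under (\ref{H}), define
\[
b=\max\Big\{\ln\frac1{4L\psi},0\Big\}\ \text{ where }\lambda_1\ge L,\qquad b=0\ \text{ elsewhere.}
\]
By (\ref{size}), $b$ vanishes where $\lambda_1\le2L$. Hence $b$ is locally Lipschitz, it is smooth on the open set $\{b>0\}$, and
\begin{equation}
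\lambda_1\le8Le^b,\qquad b\le\ln v.\label{bsize}
\end{equation}

\begin{proposition}
Let $u$ be a smooth solution to (\ref{MSS}) satisfying (\ref{H}). Then $b$ satisfies the integral Jacobi inequality
\begin{equation}
-\int\langle\nabla\varphi,\nabla b\rangle\,dv_g\ge\int_{\{b>0\}}\varphi\Big(\frac12|\nabla b|^2+\frac12|h|^2+\frac{|h'|^2}{n\psi}\Big)dv_g\label{J}
\end{equation}
for all nonnegative Lipschitz functions $\varphi$ with compact support.
\end{proposition}

\begin{proof}
Multiply (\ref{pJ}) by $\varphi\min\{(b-\varepsilon)_+/\varepsilon,1\}$, which has compact support in $\{b>0\}$, and integrate by parts. The term in which the derivative falls on the second factor is nonpositive and can be dropped. Then let $\varepsilon\to0$.
\end{proof}

\section{Proof of Theorem 1.1}

By scaling and translation, we assume $R=3$ and $u(0)=0$, so that $|u|\le3T$.

Step 1. We bound the volume. For a function $\eta(x)$, we have
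\[
\langle\nabla\eta,\nabla u\rangle=\sum_is_ic_i\,(D\eta\cdot a_i)\,\xi_i\in\R^m.
\]
Where $\lambda_1\ge L$, all $s_ic_i$ are at most $\lambda_1^{-1/2}$ and $v\le2\lambda_1$. Elsewhere $v\le C$. Since $E\ge1/2$ when $\lambda_1\ge1$, we have at all points
\begin{equation}
|\langle\nabla\eta,\nabla u\rangle|\le Cv^{-1/2}|D\eta|,\qquad v\le C+2Ev.\label{cross}
\end{equation}
Take a cut-off function $\eta\in C_0^\infty(B_3)$ equal to $1$ on $B_2$. Testing $\Delta u=0$ with $\eta^2u$ gives
\[
\int\eta^2v\,dx\le C+2\int\eta^2E\,dv_g\le C+CT\int\eta\,v^{1/2}dx.
\]
By the Cauchy-Schwarz inequality,
\begin{equation}
I_0:=\int_{B_2}dv_g\le C(1+T^2).\label{vol}
\end{equation}

Step 2. Now let $\eta\in C_0^\infty(B_2)$ satisfy $0\le\eta\le1$, $\eta=1$ on $B_1$, and $|D\eta|\le2$. For integers $q\ge1$, set
\[
I_q=\int_{B_2}(\eta b)^q\,dv_g.
\]
We use $\varphi=\eta^{q+1}b^{q-1}$ in (\ref{J}) and drop the term coming from $\nabla b^{q-1}$. This gives
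\[
\frac12\int\eta^{q+1}b^{q-1}|\nabla b|^2dv_g\le2(q+1)\int\eta^qb^{q-1}|\nabla b|\,dv_g.
\]
By the Cauchy-Schwarz inequality, the square of the last integral is at most $I_{q-1}\int\eta^{q+1}b^{q-1}|\nabla b|^2dv_g$. Hence
\begin{equation}
\int\eta^qb^{q-1}|\nabla b|\,dv_g\le4(q+1)I_{q-1}.\label{mom}
\end{equation}

Next we test $\Delta u=0$ with $(\eta b)^qu$. We have $E\ge1/2$ on $\{b>0\}$, and $b|\langle\nabla\eta,\nabla u\rangle|\le C$ by (\ref{bsize}) and (\ref{cross}). Therefore
\begin{align*}
I_q&\le2\int(\eta b)^qE\,dv_g=-2\int u\cdot\langle\nabla(\eta b)^q,\nabla u\rangle\,dv_g\\
&\le CqT\int_{B_2}(\eta b)^{q-1}\left(\eta|\nabla b|+1\right)dv_g\le Cq^2T\,I_{q-1},
\end{align*}
where we used (\ref{mom}). Iterating and using (\ref{vol}), we obtain
\[
I_q\le C\,(Cq^2T)^q(1+T^2).
\]

Step 3. By (\ref{J}), $b$ is subharmonic in the integral sense, and so is $b^q$. The mean value inequality on minimal submanifolds [MS] gives
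\[
b(0)^q\le C\int_{M\cap\BB_1}b^q\,dv_g\le CI_q.
\]
Thus $b(0)\le Cq^2T(1+T^2)^{1/q}$ for every $q$. Choosing $q=\lceil\ln(2+T)\rceil$, we get $b(0)\le CT\ln^2(2+T)$. Theorem 1.1 now follows from (\ref{bsize}).

\section{Proof of Theorem 1.2}

It suffices to take $n=m=3$, since we can add dummy variables and zero components. As in [NV] and [WY2], we produce an analytic minimal submanifold by the Cauchy-Kovalevskaya theorem and then rotate it. The new point is to arrange that the first order vanishing of $\lambda_2$ and the vanishing of $1/\lambda_1$ occur at orders $k$ and $2k+2$, with $k$ as large as we please.

Use coordinates $(\zeta,z)\in\mathbb C\times\R$, with $\zeta=t_1+\sqrt{-1}\,t_2$ and $\rho^2=|\zeta|^2+z^2$. Let $\Delta_0$ be the flat Laplacian. The graph of $(f,G):\mathbb C\times\R\to\R\times\mathbb C$ is minimal if and only if
\begin{equation}
a^{ij}f_{ij}=0,\qquad a^{ij}G_{ij}=0,\label{nd}
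\end{equation}
where $a=a(Df,DG)$ is the inverse of the matrix $\delta_{ij}+f_if_j+\operatorname{Re}(G_i\overline{G_j})$.

We need one elementary fact. Suppose that $U$ is analytic, that $U=U_z=0$ on $\{z=0\}$, and that $a^{ij}U_{ij}+B^iU_i=O(\rho^N)$ with analytic coefficients and $a(0)=I$. Then
\begin{equation}
U=O(\rho^{N+2}).\label{fact}
\end{equation}
Otherwise the leading homogeneous term of $U$ would be a nonzero harmonic polynomial with zero Cauchy data.

Step 1. Fix an integer $k>2/(p-2)$. Let $f_0=\ln\cos t_2-\ln\cos t_1$ be Scherk's solution to the minimal surface equation. For a constant $\mu>0$, set
\begin{align*}
\hat G&=\zeta^{k+1}+\mu\Big(z\bar\zeta\zeta^k-\frac{2k}3z^3\zeta^{k-1}\Big),\\
\hat f&=f_0+\frac\mu{k+1}z|\zeta|^{2k+2}+\operatorname{Re}\,(z+\sqrt{-1}\,t_1)^{2k+3}.
\end{align*}
Then
\begin{equation}
\Delta_0\hat G=0,\qquad\Delta_0(\hat f-f_0)=4(k+1)\mu z|\zeta|^{2k}.\label{hat}
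\end{equation}
The derivative $\hat f_z$ is homogeneous of degree $2k+2$. It is positive on the $z$-axis away from the origin, and it contains the term $\mu|\zeta|^{2k+2}/(k+1)$. We can therefore fix $\mu$ so large that $\hat f_z\ge2c\rho^{2k+2}$ for some $c>0$.

Step 2. Let $(f,G)$ be the analytic solution to (\ref{nd}) near the origin with the same Cauchy data on $\{z=0\}$ as $(\hat f,\hat G)$. Its gradient vanishes at the origin, so $a=I+O(\rho^2)$. Hence $a^{ij}(G-\hat G)_{ij}=O(\rho^{k+1})$, and $G=\hat G+O(\rho^{k+3})$ by (\ref{fact}). In particular
\[
G_\zeta=(k+1)\zeta^k+O(\rho^{k+1}),\qquad G_{\bar\zeta}=\mu z\zeta^k+O(\rho^{k+2}),
\]
and so
\begin{equation}
|G_{t_1}|^2-|G_{t_2}|^2=4\operatorname{Re}\big(G_\zeta\overline{G_{\bar\zeta}}\big)=4(k+1)\mu z|\zeta|^{2k}+O(\rho^{2k+2}).\label{source}
\end{equation}

Since $DG=O(\rho^k)$, we have
\[
a^{ij}(D\hat f,DG)=a^{ij}(Df_0,0)-\operatorname{Re}(G_i\overline{G_j})+O(\rho^{2k+2}).
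\]
Also $a^{ij}(Df_0,0)(f_0)_{ij}=0$ and $D^2f_0=\operatorname{diag}(1,-1,0)+O(\rho^2)$. By (\ref{hat}) and (\ref{source}),
\[
a^{ij}(D\hat f,DG)\hat f_{ij}=\Delta_0(\hat f-f_0)-|G_{t_1}|^2+|G_{t_2}|^2+O(\rho^{2k+2})=O(\rho^{2k+2}).
\]
Subtracting this from the first equation in (\ref{nd}) gives a linear equation for $f-\hat f$ to which (\ref{fact}) applies. Thus $f=\hat f+O(\rho^{2k+4})$. On a small closed cylinder $Q_r=\{|\zeta|\le r,\ |z|\le r\}$, we therefore have
\begin{equation}
f_z\ge c\rho^{2k+2},\qquad|DG|\le C\rho^k,\qquad|Df|\le\frac12.\label{orders}
\end{equation}

Step 3. For $0<\varepsilon<\pi/4$, rotate the coordinates of $\R^6$ by setting
\[
x=(\zeta,\ f\cos\varepsilon+z\sin\varepsilon),\qquad u=(z\cos\varepsilon-f\sin\varepsilon,\ G).
\]
Since $\partial_zx_3=f_z\cos\varepsilon+\sin\varepsilon>0$, the map $(\zeta,z)\mapsto x$ is a diffeomorphism of $Q_r$ onto its image. Because $\pm f(0,\pm r)>0$, this image contains a ball about the origin that does not depend on $\varepsilon$. On that ball, $u=u_\varepsilon(x)$ is an analytic solution to (\ref{MSS}). It is bounded uniformly in $\varepsilon$, and $\partial_3u^1_\varepsilon(0)=\cot\varepsilon$.

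By (\ref{orders}), $\lambda_1\le C/\partial_zx_3\le C\rho^{-2k-2}$. On the plane $\ker du^1$, we have $|dz|\le C|d\zeta|\le C|dx|$, and so $|du|=|dG|\le C\rho^k|dx|$. The min-max characterization of singular values gives $\lambda_2\le C\rho^k$. Hence
\[
\lambda_1\lambda_2^p\le C\rho^{(p-2)k-2}\le\Lambda
\]
if $r$ is chosen small, independently of $\varepsilon$. Rescaling to the unit ball and letting $\varepsilon\to0$ proves Theorem 1.2.

\section{Proof of Theorem 1.3}

We use Allard's compactness and regularity theorems [A], and the following four results.

\begin{enumerate}
\item[(a)] [DJX, Theorem 1.1]. Every tangent cone at infinity of an entire minimal graph with bounded 2-dilation has multiplicity one.
\item[(b)] Wickramasekera [Wi]. Let $W$ be a stationary integral $n$-varifold in $\R^{n+1}$ with $\int|A|^2\varphi^2\le\int|\nabla\varphi|^2$ for all $\varphi\in C_0^\infty(\reg W)$, where $A$ is the second fundamental form. Suppose that $W$ has no \emph{classical singularity}, that is, no point near which its support is a union of three or more $C^{1,\alpha}$ hypersurfaces meeting only along a common boundary. Then its singular set is empty if $n\le6$, discrete if $n=7$, and of dimension at most $n-7$ if $n\ge8$.
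\item[(c)] Ilmanen [I]. If the supports of two stationary integral $n$-varifolds in $\R^{n+1}$ meet in an $\mathcal H^{n-2}$-null set, then they are disjoint.
\item[(d)] Zhu [Z]. Let $S$ be the regular part of a stationary integral $(n-1)$-varifold in $\mathbb S^n$ with no classical singularity. If $S$ is orientable and not totally geodesic, then the infimum of $\int_S(|\nabla\phi|^2-|A|^2\phi^2)/\int_S\phi^2$ over $\phi\in C_0^\infty(S)$ is at most $-(n-1)$.
\end{enumerate}

Assume that $\lambda_1\lambda_2\le\Lambda$, that $u(0)=0$, and that $Du$ is unbounded. Then (\ref{H}) holds. The matrix $X=(\sum_jv\,g^{ij}\partial_ju^\alpha)$ has divergence free rows, and its singular values $vs_ic_i$ are now \emph{bounded}. For a smooth map $F:\R^m\to\R^m$ and a cut-off function $\eta(x)$, we have
\begin{equation}
\int\eta\sum_i\langle DF(u)\nabla_iu,\nabla_iu\rangle\,dv_g=-\int F(u)\cdot X D\eta\,dx.\label{test}
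\end{equation}
Taking $F(y)=y/\sqrt{1+|y|^2}$, using $v\le C+2Ev$, and scaling, we recover the bound $\operatorname{Vol}(M\cap\BB_r)\le Cr^n$ of [DJX].

Given $R_j\to\infty$, let $M_j=M/R_j$ be the graph of $u_j(x)=u(R_jx)/R_j$. Along a subsequence, $M_j$ converges to a stationary integral cone $V$, which has multiplicity one by (a). The supports converge locally in Hausdorff distance. From (\ref{J}) and the volume bound,
\begin{equation}
\int_{M_j\cap\BB_r\cap\{b>0\}}\Big(|\nabla b|^2+|h|^2+\frac{|h'|^2}\psi\Big)\le Cr^{n-2}.\label{energy}
\end{equation}
We regard $b$ as a function of the tangent plane. It extends continuously, with values in $[0,\infty]$, to the closure of the set of graphical planes with $\lambda_1\lambda_2\le\Lambda$. The planes with $b=\infty$ have the form $P\times\R\xi$, where $P\subset\R^n$ is a hyperplane and $\xi\in\R^m$ is a unit vector.

Step 1. We show that $b=\infty$ almost everywhere on $V$. Using the test function $\varphi e^{-b/4}$ in (\ref{J}), we get
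\[
\int_{M_j}\varphi\,e^{-b/4}|\nabla b|^2\le-16\int_{M_j}e^{-b/4}\Delta\varphi.
\]
Let $\varphi=\varphi(r)$ be a radial cut-off function on $\R^{n+m}$. On the cone $V$, the function $b$ is constant along rays, $\Delta\varphi=\varphi''+(n-1)\varphi'/r$, and $\int_0^\infty(r^{n-1}\varphi')'dr=0$. So the right side tends to zero, and
\begin{equation}
\int_{M_j\cap\BB_r}e^{-b/4}|\nabla b|^2\to0\quad\text{for every }r.\label{van}
\end{equation}

Fix $N>0$ and put $K=8Le^{N+1}+1$. Let $\chi$ be a smooth decreasing function with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$, and set
\[
f_j=\chi(b-N)\,\chi(|u_j|-K).
\]
Where $b\le N+1$, we have $\lambda_1\le K-1$. The position vector is tangent to $V$, so $V$ gives no mass to the compact set $\{|x|\le1,\ K\le|y|\le K+1,\ b\le N+1\}$. Together with (\ref{van}), this shows that $\int_{B_1}|Df_j|\,dx\to0$. By the Poincar\'e inequality, a subsequence of $f_j$ converges in $L^1(B_1)$ to a constant.

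Suppose that the constant is positive. Then the measure of $\{x\in B_1:|u_j|\ge K+1\}$ tends to zero. Apply (\ref{test}) to $u_j$ with $F(y)=\beta(|y|)y/|y|$, where $\beta$ is smooth and bounded, vanishes on $[0,K+1]$, and has $\beta'>0$ beyond. Since $DF\ge0$, and $DF>0$ for $|y|>K+1$, we find
\[
\operatorname{Vol}\big(M_j\cap\{|x|<3/4,\ K+2<|y|<K+4\}\big)\to0.
\]
By the monotonicity formula, $|u_j|$ omits the value $K+3$ on $B_{1/2}$ for large $j$. As $u_j(0)=0$, it follows that $|u_j|<K+3$ there. Theorem 1.1 then bounds $Du$ on $B_{R_j/4}$ uniformly in $j$, a contradiction.

Hence $f_j\to0$ in $L^1(B_1)$. So $V$ gives no mass to $\{|x|<1,\ |y|<K,\ b<N\}$, and by homogeneity none to $\{b<N\}$. Now let $N\to\infty$.

Step 2. We split $V$ into cylinders. Set $\tau=\min\{b,1\}$ and
\[
\Xi=\big(\langle\nabla u^\alpha,\nabla u^\beta\rangle\big)=\sum_is_i^2\,\xi_i\otimes\xi_i.
\]
On the plane $P\times\R\xi$, we have $\Xi=\xi\otimes\xi$. On $\{b>0\}$,
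\[
|\nabla\Xi|\le C(c_1|h|+|h'|)\le Ce^{-b/2}\big(|h|+|h'|/\sqrt\psi\big).
\]
By (\ref{energy}), Step 1, and the Cauchy-Schwarz inequality, $\int_{M_j\cap\BB_r}|\nabla(\tau\Xi)|\to0$. For a smooth function $\phi$ and a compactly supported vector field $Z$, it follows that
\[
\int_{M_j}\phi(\tau\Xi)\operatorname{div}_{M_j}Z=-\int_{M_j}\langle\nabla\phi(\tau\Xi),Z\rangle\to0.
\]
Thus $\phi(\Xi)V$ is stationary. By approximation, so is the restriction of $V$ to $\{\Xi\in\mathcal E\}$ for every Borel set $\mathcal E$.

Each nonzero restriction is a stationary integral cone, so its mass in $\BB_1$ is at least $|B_1|$. Therefore $\Xi$ takes only finitely many values $\xi^a\otimes\xi^a$, and $V=\sum_aV_a$ accordingly. The position vector is tangent to $V_a$, so $V_a$ is supported in $\R^n\times\R\xi^a$. Testing its stationarity with $Z=\varphi\,\xi^a$ shows that it is invariant under translation along $\xi^a$. So the support of $V_a$ is $\Sigma_a\times\R\xi^a$ for a cone $\Sigma_a\subset\R^n$. These supports are disjoint away from $\{y=0\}$.

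Step 3. We verify the hypotheses of (b) for $V_a$, regarded as a varifold in $\R^n\times\R\xi^a=\R^{n+1}$.

Step 3.1. By Allard's theorem, $M_j$ converges smoothly to $V_a$ near its regular points with $y\ne0$. There $h'\to0$, because the normals $\nu_\alpha$ with $\alpha\ge2$ become orthogonal to $\R^n\times\R\xi^a$. By (\ref{lapw}), the positive function $w$ satisfies
\begin{equation}
\Delta w+q_jw=0\ \text{ on }M_j,\qquad q_j\to|A|^2\ \text{ locally uniformly.}\label{lin}
\end{equation}
Hence $\int q_j\varphi^2\le\int|\nabla\varphi|^2$, and the stability inequality on $\reg V_a$ follows in the limit. The restriction $y\ne0$ is removed by translating the test function along $\xi^a$.

Step 3.2. We exclude classical singularities by a slicing argument of Schoen-Simon [SS]. Suppose that there is one. By translation invariance, we may place it at a point $(x_0,\xi^a)$, and the common boundary contains the direction $\xi^a$. Put $z=y\cdot\xi^a$. Choose coordinates $x-x_0=(x',x'')\in\R^2\times\R^{n-2}$ in which this boundary is $x'=\vartheta(x'')$, with $\vartheta(0)=0$ and $D\vartheta(0)=0$. Let $\mathbf n_1,\dots,\mathbf n_l\in\R^2$, $l\ge3$, be the unit vectors pointing into the sheets at this point. They are distinct by the Hopf boundary point lemma.

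Fix a small $r$. For $\sigma\ll r$, let
\[
\mathcal T_\sigma=\{|x'-\vartheta(x'')|\le\sigma,\ |x''|\le r,\ |z-1|\le r,\ |y-z\xi^a|\le r\}.
\]
For large $j$ and almost every value of $(x'',z)$, the corresponding slice of $M_j\cap\mathcal T_\sigma$ is a compact curve with exactly $l$ endpoints, one near each sheet. Since $M_j$ is a graph over $x$, the slice projects injectively into a disk in the $x'$-plane. If all its arcs joined sheets with opposite directions, two of the projected arcs would cross. So some arc joins sheets with directions $\mathbf n$ and $\mathbf n'\ne-\mathbf n$.

Let $\vec M_j$ be the unit $n$-vector orienting $M_j$, and let $\vec e$ orient the common boundary. At the two ends of this arc, $b>1$, and $\vec M_j$ is close to $-\mathbf n\wedge\vec e$ and to $\mathbf n'\wedge\vec e$, up to a common sign. So $\tau\vec M_j$ changes by at least a fixed $c>0$ along the arc. By the coarea formula and (\ref{energy}),
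\[
cr^{n-1}\le C\int_{M_j\cap\mathcal T_\sigma}|\nabla(\tau\vec M_j)|\le C\operatorname{Vol}(M_j\cap\mathcal T_\sigma)^{1/2}.
\]
The upper limit of the right side as $j\to\infty$ is at most $C\sqrt\sigma$. Letting $\sigma\to0$ gives a contradiction.

Thus (b) applies. By translation invariance, $V_a$ is smooth if $n\le7$.

Step 4. We show that $\reg V$ is connected. Since the singular set is small, each component of $\reg V_a$ defines a stationary cone, whose support contains the origin. Two such supports could meet only in the singular set, contrary to (c). So $\reg V_a$ is connected.

Suppose that there are two cylinders, with $\xi^1\ne\pm\xi^2$. By (c), applied to $\Sigma_1\times\R$ and $\Sigma_2\times\R$, the cones $\Sigma_1$ and $\Sigma_2$ have a common regular point $x_0$. For $a=1,2$, let $\Gamma_j^a$ be the projection to $\R^n$ of the part of $M_j\cap\{y\cdot\xi^a=1\}$ near $(x_0,\xi^a)$. Then $\Gamma_j^a$ converges smoothly to $\Sigma_a$ near $x_0$. Moreover $\Gamma_j^1\cap\Gamma_j^2=\emptyset$, since $u_j$ is close to $\xi^a$ on $\Gamma_j^a$. Hence $\Sigma_1$ and $\Sigma_2$ touch at $x_0$ without crossing. By the strong maximum principle, they coincide near $x_0$.

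The region $\Omega_j$ between $\Gamma_j^1$ and $\Gamma_j^2$ therefore has volume tending to zero. Let $\varphi\ge0$ be a cut-off function supported near $x_0$, with $\varphi(x_0)>0$. The matrices $X_j$ associated with $u_j$ are bounded and divergence free, so
\[
\int_{\Gamma_j^1\cup\Gamma_j^2}\varphi\,X_j\nu=\int_{\Omega_j}X_jD\varphi\,dx\to0,
\]
where $\nu$ is the outer normal. The left side is the integral of $\varphi$ times the conormal derivative of $u_j$ over the corresponding hypersurfaces of $M_j$. It converges to $(\pm\xi^1\pm\xi^2)\int_{\Sigma_1}\varphi\ne0$, a contradiction.

So $V$ is a single cylinder $\Sigma\times\R\xi$. The smooth convergence and (\ref{lin}) now hold on all of $\reg V$, which is connected and inherits an orientation from the $M_j$. If $V$ were a plane, then $M$ would be a plane by the monotonicity formula, and $Du$ would be bounded. Hence $V$ is not a plane, and $n\ge8$.

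Step 5. Let $\kappa(R)>0$ be a median of $w$ on $M\cap\BB_R$ with respect to volume. We show that $\kappa$ decays faster than $1/R$ along a sequence of scales with bounded ratios. The use of (d) to obtain decay of positive Jacobi fields on singular cones follows Z. Wang [Wz].

Step 5.1. Choose an open set $U\Subset\reg V\cap\BB_1$ carrying more than half the mass of $V$ in $\BB_1$. For large $j$, the part of $M_j$ lying over $U$ contains points with $w\le\kappa(R_j)$ and points with $w\ge\kappa(R_j)$. By (\ref{lin}) and the Harnack inequality, along a subsequence,
\begin{equation}
\frac w{\kappa(R_j)}\to\bar w>0\ \text{ locally uniformly on }\reg V,\qquad\Delta\bar w+|A|^2\bar w=0.\label{wbar}
\end{equation}

By (d), there is a smooth domain $\mathcal D\Subset\reg V\cap\partial\BB_1$ whose first Dirichlet eigenfunction $\phi>0$ satisfies $\Delta\phi+|A|^2\phi=\mu\phi$ on the link, with $\mu\ge n-2$. Set $I(r)=\int_{\mathcal D}\bar w(r\,\cdot)\,\phi$. Since the outer normal derivative of $\phi$ is nonpositive, Green's formula gives
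\[
I''+\frac{n-1}rI'+\frac\mu{r^2}I\le0.
\]
Let $\gamma=1+1/n$. Then $\gamma(n-2-\gamma)<n-2\le\mu$, so
\[
\big(r^{n-1-2\gamma}(r^\gamma I)'\big)'\le0.
\]
Here $n-1-2\gamma\ge1$. If $(r^\gamma I)'$ were positive somewhere, then $r^\gamma I$ would tend to $-\infty$ as $r\to0$. So $r^\gamma I$ is nonincreasing. By the scale invariant Harnack inequality on $\reg V$, we get $\sup_{\Theta U}\bar w\le C\Theta^{-\gamma}$ for $\Theta\ge1$. Since $\Theta U$ carries more than half the mass of $V$ in $\BB_\Theta$,
\begin{equation}
\limsup_{j\to\infty}\frac{\kappa(\Theta R_j)}{\kappa(R_j)}\le C\Theta^{-\gamma}\quad\text{for every }\Theta\ge1,\label{decay}
\end{equation}
with $C$ independent of $\Theta$.

Step 5.2. We claim that there are $R_0$ and $\Theta_0$ such that every $R\ge R_0$ admits $\Theta\in[2,\Theta_0]$ with $\Theta\,\kappa(\Theta R)\le\kappa(R)/2$. If not, there are $R_j\ge j$ for which this inequality fails for all $\Theta\in[2,j]$. That contradicts (\ref{decay}) for a large fixed $\Theta$, because $\gamma>1$. Iterating the claim gives radii $r_k$ with
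\begin{equation}
2\le r_{k+1}/r_k\le\Theta_0,\qquad r_k\,\kappa(r_k)\to0.\label{scales}
\end{equation}

Step 6. We show that the image of $u$ lies on a line. Let
\[
H(R)=\min_{|e|=1}\ \sup_{M\cap\BB_R}|u-(u\cdot e)e|.
\]
This function is nondecreasing, and $H(R)\le R$. Suppose that $H$ is not identically zero. Since $H(r_k)/r_k$ is bounded, we have $H(r_{k+1})\le2\Theta_0H(r_k)$ for infinitely many $k$. By (\ref{scales}), there is a subsequence $R_j$ of the $r_k$ with
\begin{equation}
H(2R_j)\le2\Theta_0H(R_j),\qquad\frac{\kappa(R_j)}{\varepsilon_j}\to0,\quad\text{where }\varepsilon_j=\frac{H(2R_j)}{R_j}.\label{good}
\end{equation}
Passing to a further subsequence, we apply Steps 1--5.1 to these $R_j$, with limit $V=\Sigma\times\R\xi$.

Let $e^j$ be a unit vector attaining $H(2R_j)$. By Hausdorff convergence, $\varepsilon_j\to0$, and we may assume $e^j\to\xi$. The functions
\[
z_j=u_j\cdot e^j,\qquad Y_j=\frac{u_j-z_je^j}{\varepsilon_j}
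\]
are harmonic on $M_j$, and $|Y_j|\le1$ on $M_j\cap\BB_2$. Along a subsequence, $Y_j$ converges smoothly on compact subsets of $\reg V\cap\BB_2$ to a harmonic map $Y$, while $z_j\to z=y\cdot\xi$. The bound on the 2-dilation gives $s_1s_2\le\Lambda c_1c_2\le Cw$. Therefore, by (\ref{wbar}) and (\ref{good}),
\[
|dz_j\wedge dY_j|\le\frac{Cs_1s_2}{\varepsilon_j}\le C\,\frac w{\kappa(R_j)}\cdot\frac{\kappa(R_j)}{\varepsilon_j}\to0
\]
on these compact subsets. Thus $Y$ is locally a function of $z$ alone. It is harmonic, $z$ is the coordinate along the factor $\R\xi$, and $\reg V\cap\BB_2$ is connected. So $Y=y_0+zy_1$ for constant vectors $y_0,y_1\in\R^m$.

The harmonic maps $Y_j-y_0-z_jy_1$ are uniformly bounded on $M_j\cap\BB_2$, and they tend to zero away from the singular set of $V$, which has no mass. So they tend to zero in $L^1(M_j\cap\BB_2)$. By the mean value inequality, they tend to zero uniformly on $M_j\cap\BB_1$. Evaluating at the origin gives $y_0=0$. Hence
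\[
\sup_{M_j\cap\BB_1}\big|u_j-z_j(e^j+\varepsilon_jy_1)\big|=o(\varepsilon_j).
\]
This means that $H(R_j)=o(H(2R_j))$, contradicting (\ref{good}).

Therefore $H\equiv0$, and $u=f\xi$ for a constant unit vector $\xi$. For such maps, (\ref{MSS}) is the minimal surface equation for $f$. We saw in Step 4 that $n\ge8$, so Theorem 1.3 is proved.

\end{document}
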